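\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand*{\dd}{\,\mathrm{d}}
\newcommand*{\ZZ}{\mathbf{Z}}
\newcommand*{\RR}{\mathbf{R}}
\newcommand*{\CC}{\mathbf{C}}
\newcommand*{\SL}{\mathbf{SL}}
\newcommand*{\HH}{\mathcal{H}}
\newcommand*{\BB}{\mathcal{B}}
\newcommand*{\EE}{\mathcal{E}}
\newcommand*{\se}{\subseteq}
\newcommand*{\inv}{^{-1}}
\newcommand*{\fhi}{\varphi}
\newcommand*{\one}{\boldsymbol{1}}
\newcommand*{\smooth}[1]{{#1}_{\mathrm{sm}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
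\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Inadmissible representations of non-amenable groups]{Inadmissible Hilbert representations\\ of non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every non-amenable totally disconnected locally compact second countable group is shown to have an irreducible Hilbert space representation that is not admissible. For tree groups and reductive $p$-adic groups, all operators can be taken of norm at most $1+\varepsilon$, which is optimal. On the way, we prove the conjecture of Caprace, Kalantar and Monod that groups of type~I have a cocompact amenable subgroup.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
By a \textbf{t.d.\ group} we mean a totally disconnected locally compact second countable group. Representations are complex and strongly continuous. A representation on a Banach space $V\neq 0$ is \textbf{topologically irreducible} if $0$ and $V$ are the only closed invariant subspaces. It is \textbf{admissible} if the space $V^U$ of $U$-fixed vectors is finite-dimensional for each compact open subgroup $U$. We write $\smooth V$ for the union of all $V^U$, the space of \textbf{smooth} vectors. An invariant subspace of $\smooth V$ is \textbf{algebraically irreducible} if it is a simple module, no topology being involved.

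Irreducible \emph{unitary} representations are admissible for the best understood non-amenable t.d.\ groups. This is due to Bernstein~\cite{Bernstein} for reductive groups over non-Archimedean local fields and to Olshanskii~\cite{Olshanskii} for the automorphism group $\Aut(T)$ of a regular tree. Houdayer and Morando~\cite{HM} have just extended it to all closed subgroups acting minimally on a locally finite tree and doubly transitively on its boundary.

Without unitarity, the invariant subspace problem interferes. Soergel~\cite{Soergel}, following an idea attributed to Vogan, turned the operators of Enflo and Read~\cite{Enflo,Read} into an inadmissible irreducible Banach representation of $\SL(2,\RR)$; see~\cite{ACD} for a converse. Monod~\cite{Monod26} did the same for $\Aut(T)$, and showed that the smooth vectors of his representations contain no algebraically irreducible subrepresentation. His construction starts from an operator on a Banach space $W$ and takes place on $L^p(\partial T,W)$.

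The invariant subspace problem has since been settled for Hilbert spaces by Claude (Anthropic)~\cite{Claude}; another full account is in~\cite{CCFH}. The statement is:
\begin{equation}\label{eq:ISP}\tag{$*$}
\parbox{0.82\textwidth}{\emph{There is a bounded operator on $W=\ell^2$ whose only closed invariant subspaces are $0$ and $W$.}}
\end{equation}
As foreseen in~\cite{Monod26}, this immediately gives a Hilbert space example for $\Aut(T)$. Two questions remain. For which groups do such representations exist? And how close to unitary can they be?

\subsection{The results}
It turns out that no tree, and in fact no geometry of any kind, is needed.

\begin{ithm}\label{ithm:general}
Every non-amenable t.d.\ group $G$ has a topologically irreducible representation on a Hilbert space $V$ that is not admissible.

If $G$ is of type~I, one can arrange in addition that $\smooth V$ contains no non-zero algebraically irreducible subrepresentation.
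\end{ithm}

The representations of~\cite{Monod26} on $L^2(\partial T,\ell^2)$ are never uniformly bounded. Indeed, a bound would make the normalized inducing operator similar to a unitary one, by Sz.-Nagy's theorem, and this would produce invariant subspaces. A different construction gives the best possible bound.

\begin{ithm}\label{ithm:bounded}
Let $G$ be a t.d.\ group. Suppose that a closed cocompact subgroup $H<G$ acts continuously on a tree, and that some non-abelian free subgroup of $H$ acts freely.

Then for every $\varepsilon>0$ there is a topologically irreducible inadmissible representation $\pi$ of $G$ on a Hilbert space $V$ such that
\begin{equation*}
\|\pi(g)\|\leq 1+\varepsilon \kern6mm \forall\, g\in G.
\end{equation*}
The hypothesis holds for every non-amenable closed group of automorphisms of a locally finite tree. It also holds for every connected reductive group of positive semisimple rank over a non-Archimedean local field.
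\end{ithm}

For $\Aut(T)$ and for reductive groups one cannot take $\varepsilon=0$, since $\pi$ would then be unitary. For these groups $\smooth V$ again contains no algebraically irreducible subrepresentation. Replacing the norm of $V$ by $\sup_g\|\pi(g)\cdot\|$, one also obtains \emph{isometric} examples on Banach spaces arbitrarily close to Hilbert space.

\medskip
A group that is not of type~I already has an inadmissible irreducible unitary representation. The difficulty in Theorem~\ref{ithm:general} is therefore to find, in an arbitrary group of type~I, a subgroup from which to induce. It is resolved by the following statement, conjectured by Caprace, Kalantar and Monod~\cite{CKM}. Here the group need not be totally disconnected.

\begin{ithm}\label{ithm:typeI}
Every second countable locally compact group of type~I has a closed cocompact amenable subgroup.
\end{ithm}

The conjecture was verified in~\cite{CKM} for groups acting on locally finite trees and for hyperbolic groups with a uniform lattice, after earlier work of Houdayer and Raum~\cite{HR}. The same conclusion had been obtained for Gelfand pairs by Monod~\cite{Monod20}.

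\medskip
One would like to know that a compactly generated t.d.\ group has an inadmissible irreducible representation if and only if it is not compact. We prove this with one possible exception.

\begin{icor}\label{icor:cg}
Let $G$ be a compactly generated non-compact t.d.\ group. Then $G$ has a topologically irreducible inadmissible representation on a Hilbert space, except perhaps if $G$ is amenable and some closed cocompact normal subgroup of $G$ has a non-discrete topologically simple quotient.
\end{icor}

Such a quotient would be a non-discrete, compactly generated, amenable simple t.d.\ group, and to our knowledge no example is known. We have not been able to exclude this case. Nor do we know whether the bound of Theorem~\ref{ithm:bounded} can be achieved for all non-amenable groups.

\medskip
A few words on sources. Using an operator without invariant subspaces as the parameter of a family of representations is the idea of~\cite{Soergel,Monod26}; our version needs no irreducibility criterion for the family. The family behind Theorem~\ref{ithm:bounded} is due to Pytlik--Szwarc, Pimsner and Valette~\cite{PS,Pimsner,Valette}. The proof of Theorem~\ref{ithm:typeI} uses the classical ground state transformation, in a way related to the work of Hiai and Izumi on amenable fusion algebras~\cite{HI}, and a norm comparison for positive vectors as in~\cite{Shalom}. It does not depend on~\eqref{eq:ISP}. If one prefers to rely only on~\cite{Enflo,Read}, the other results hold with Banach spaces in place of Hilbert spaces; see Remark~\ref{rem:Banach}.

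\section{Proofs}
Unless otherwise stated, $G$ is a t.d.\ group and $U<G$ is a fixed compact open subgroup, with Haar probability measure $p_U$. For a representation $\pi$ and a finite measure $a$ on $G$, we write $\pi(a)=\int\pi(g)\dd a(g)$. Here $a$ has compact support unless $\pi$ is unitary. Thus $\pi(p_U)$ is a projection onto the $U$-fixed vectors, and $\pi(a)=\pi(p_U)\pi(a)\pi(p_U)$ when $a$ is bi-$U$-invariant. A measure is \textbf{symmetric} if it is invariant under inversion.

\subsection{Operators as parameters}
A \textbf{holomorphic family} consists of representations $\pi_z$ of $G$ on one Hilbert space $\HH$, for $z$ in an open subset of $\CC$, such that $z\mapsto\pi_z(g)$ is holomorphic for each $g$ and $\|\pi_z(g)\|$ is bounded on compact sets of pairs $(z,g)$.

We call an eigenvalue $\lambda\neq0$ of an operator \textbf{exposed} if the rest of the spectrum lies in a closed disc not containing $\lambda$, and the Riesz projection at $\lambda$ has rank one. An exposed eigenvalue persists under small perturbations. Together with its Riesz projection, it varies continuously or holomorphically when the operator does~\cite[IV.3 and VII.1]{Kato}.

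\begin{prop}\label{prop:substitute}
Let $(\pi_z)$ be a holomorphic family defined near a closed disc $D$ with centre $z_0$, and let $a$ be a compactly supported bi-$U$-invariant measure. Suppose that $\pi_{z_0}(a)$ has an exposed eigenvalue whose continuation $\lambda(z)$ satisfies $\lambda'(z_0)\neq0$.

Then for every $\varepsilon>0$ there is a topologically irreducible representation $\pi$ on a Hilbert space $V$ with $\dim V^U=\infty$ and
\begin{equation*}
\|\pi(g)\|\leq\|\pi_{z_0}(g)\|+\varepsilon\sup_{z\in D}\|\pi_z(g)\| \kern6mm\forall\,g\in G.
\end{equation*}
If moreover $\pi_z(p_U)$ is independent of $z$ and has finite rank, then $\smooth V$ contains no non-zero algebraically irreducible subrepresentation.
\end{prop}

\begin{proof}
Let $E(z)$ be the Riesz projection of $\pi_z(a)$ at $\lambda(z)$. After shrinking $D$, the following three properties hold on $D$.

First, $E(z)$ is a uniform limit of polynomials in $\pi_z(a)$ with constant coefficients. Indeed, there are two disjoint closed discs whose interiors contain, for all $z\in D$, the point $\lambda(z)$ and the rest of the spectrum respectively. By Runge's theorem, a sequence of polynomials tends uniformly to $1$ on the first disc and to $0$ on the second.

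Secondly, $\lambda$ does not vanish and $z$ is a uniform limit of polynomials in $\lambda(z)$. For this, take the Taylor polynomials of the local inverse of $\lambda$.

Thirdly, $E(z)=I(z)J(z)$ and $J(z)I(z)=1$ for holomorphic $I(z)\colon\CC\to\HH$ and $J(z)\colon\HH\to\CC$. Explicitly, if $v_0$ is a unit vector in the range of $E(z_0)$, take $I(z)t=tE(z)v_0$ and $J(z)v=\langle E(z)v,v_0\rangle/\langle E(z)v_0,v_0\rangle$.

Let $r$ be the radius of $D$. Let $\alpha\colon W\to W$ be as in~\eqref{eq:ISP}, rescaled so that $\sum_{k\geq1}(\|\alpha\|/r)^k\leq\varepsilon$. Given an operator-valued function $A(z)=\sum_k A_k(z-z_0)^k$ holomorphic near $D$, define
\begin{equation*}
\widehat A=\sum_{k\geq0}A_k\otimes\alpha^k
\end{equation*}
on Hilbert tensor products with $W$. This operation respects sums and products. Cauchy's estimates give
\begin{equation}\label{eq:Cauchy}
\big\|\widehat A-A(z_0)\otimes1\big\|\leq\varepsilon\sup_{z\in D}\|A(z)\|,
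\end{equation}
so that it also respects uniform limits.

Applying it to $z\mapsto\pi_z(g)$, we obtain a representation $\widehat\pi$ on $\HH\otimes W$ satisfying the required bound. It is strongly continuous: each Taylor coefficient is so by Cauchy's formula, and the series converges locally uniformly in $g$. We have
\begin{equation*}
\widehat J\,\widehat I=1_W,\kern6mm \widehat I\,\widehat J=\widehat E,\kern6mm \widehat\pi(a)\,\widehat I=\widehat I\,\widehat\lambda .
\end{equation*}
Moreover, $\widehat E$ is a norm limit of polynomials in $\widehat\pi(a)$, and $\alpha$ is a norm limit of polynomials in $\widehat\lambda$. Since $\widehat\lambda$ is invertible, $\widehat IW$ lies in the range of $\widehat\pi(a)$ and hence consists of $U$-fixed vectors.

Let $V_1$ be the closed invariant subspace generated by $\widehat IW$, and set
\begin{equation*}
V_2=\big\{v\in V_1 : \widehat J\,\widehat\pi(g)v=0 \kern2mm\forall\,g\in G\big\}.
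\end{equation*}
We define $\pi$ to be the representation on $V=V_1/V_2$. It inherits the bound, and $W$ injects into $V^U$ because $\widehat J\,\widehat I=1_W$.

To prove irreducibility, consider a closed invariant subspace $V'$ with $V_2\subsetneq V'\se V_1$. It contains some $v$ with $\widehat Jv\neq0$, and it also contains $\widehat Ev=\widehat I\,\widehat Jv$. Therefore the closed subspace $\{w\in W:\widehat Iw\in V'\}$ is non-zero. This subspace is invariant under $\widehat\lambda$, hence under $\alpha$, and so it is all of $W$. Thus $V'=V_1$.

\smallskip
For the last statement, let $\mathcal A$ be the convolution algebra of compactly supported bi-$U$-invariant measures. If $\pi_z(p_U)$ is constant of rank $n$, then $\mathcal A$ acts on $(\HH\otimes W)^U=\CC^n\otimes W$ by $n\times n$ matrices with commuting entries. Its action on the subquotient $V^U$ therefore satisfies a polynomial identity.

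Suppose that $0\neq S\se\smooth V$ is algebraically irreducible. Then $S$ is dense in $V$, so that $S^U=\pi(p_U)S$ is dense in $V^U$. On the other hand, $S^U$ is a simple $\mathcal A$-module. By Kaplansky's theorem~\cite{Kaplansky}, a primitive algebra with a polynomial identity is finite-dimensional over its centre, which is a field. Here this field has countable dimension over $\CC$, so it is $\CC$. Hence $S^U$ is finite-dimensional, contradicting its density in $V^U$.
\end{proof}

\begin{rem}\label{rem:Banach}
The same proof works for any infinite-dimensional Banach space $W$ carrying an operator without non-trivial closed invariant subspaces, provided we use projective tensor products. The space $V$ is then a Banach space. This is the only place where~\eqref{eq:ISP} is used.
\end{rem}

\subsection{Induction}
Let $H<G$ be closed and cocompact, and write $G=\bigsqcup_{i=1}^n Ug_iH$ with $g_1=e$. Let $\delta\colon H\to\RR_{>0}$ be the ratio of the modular functions of $H$ and $G$. Recall that functions $\psi$ on $G$ with $\psi(yh)=\delta(h)\psi(y)$ for $h\in H$ have a positive integral over $G/H$ which is invariant under left translations. By $U$-invariance, it has the form
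\begin{equation*}
\oint\psi=\sum_{i=1}^n c_i\int_U\psi(ug_i)\dd p_U(u)\kern6mm\text{with }c_i>0.
\end{equation*}
Given a representation $\sigma$ of $H$ on a Hilbert space $\mathcal K$, the representation $\Ind\sigma$ is given by left translations on the functions $F\colon G\to\mathcal K$ such that
\begin{equation*}
F(yh)=\delta(h)^{1/2}\sigma(h)\inv F(y)\kern6mm(y\in G,\ h\in H).
\end{equation*}
When $\sigma$ is unitary, the norm is given by $\|F\|^2=\oint\|F(\cdot)\|^2$.

To cover the general case, choose a continuous section $s\colon G/H\to\bigcup_i Ug_i$; it exists because $U$ is profinite. Let $\nu$ be the image in $G/H$ of the measure $\sum_i c_i\,p_Ug_i$. The map $F\mapsto F\circ s$ realizes $\Ind\sigma$ on $L^2(G/H,\nu;\mathcal K)$, with the same norm as before if $\sigma$ is unitary. In this model, $(\Ind\sigma)(g)$ is a unitary operator independent of $\sigma$, followed by multiplication by
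\begin{equation*}
x\longmapsto\sigma\big(s(g\inv x)\inv g\inv s(x)\big)\inv .
\end{equation*}
The argument of $\sigma$ is continuous in $(g,x)$, and $G/H$ is compact. It follows that induction preserves strong continuity, uniform bounds and holomorphic families. It also preserves norm-continuous dependence on a parameter, uniformly on compact subsets of the group.

A $U$-fixed vector $F$ is a left $U$-invariant function, determined by its values $F(g_i)$. Call a positive bi-$U$-invariant measure $a$ \textbf{ample} if its support contains all $g_ig_j\inv$. If $\sigma$ is a character with values in $\RR_{>0}$, then the $U$-fixed vectors form a copy of $\CC^n$, on which an ample measure acts by a matrix with strictly positive entries. By the Perron--Frobenius theorem, the spectral radius of that matrix is an exposed eigenvalue of $(\Ind\sigma)(a)$, with a strictly positive eigenvector.

\begin{prop}\label{prop:character}
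Suppose that a closed cocompact subgroup $H<G$ has a non-trivial continuous homomorphism $\chi\colon H\to\RR_{>0}$.

Then $G$ has a topologically irreducible inadmissible representation on a Hilbert space $V$ such that $\smooth V$ contains no non-zero algebraically irreducible subrepresentation.
\end{prop}

\begin{proof}
Consider the holomorphic family $\pi_z=\Ind\chi^z$, for $z\in\CC$. As $\chi$ is trivial on compact subgroups, $\pi_z(p_U)$ is independent of $z$, of rank $n$.

Choose $h\in H$ with $\chi(h)\neq1$ and a compactly supported ample measure $a$ with $h\in\supp a$. For real $z$, the Perron--Frobenius eigenvalue $\lambda(z)$ of $\pi_z(a)$ is exposed, hence real-analytic in $z$. It dominates the first diagonal entry of the matrix, so that
\begin{equation*}
\lambda(z)\geq a(hU)\,\delta(h)^{-1/2}\chi(h)^z .
\end{equation*}
Thus $\lambda$ is unbounded on $\RR$, and $\lambda'(z_0)\neq0$ for some real $z_0$. Now apply Proposition~\ref{prop:substitute}.
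\end{proof}

The next lemma will be used for both Theorem~\ref{ithm:bounded} and Theorem~\ref{ithm:typeI}. Fix an ample symmetric probability measure $a$, possibly of non-compact support. For a unitary representation $\sigma$ of $H$, let $r(\sigma)$ be the maximum of the spectrum of the self-adjoint operator $(\Ind\sigma)(a)$. For the trivial representation, $r(1)>0$ is the Perron--Frobenius eigenvalue.

\begin{lem}\label{lem:gap}
We have $r(\sigma)\leq r(1)$. In case of equality, there are unit vectors $\eta_k$ with $\sigma(h)\eta_k-\eta_k\to0$ uniformly on compact subsets of $H\cap\supp a$. If in addition $r(\sigma)$ is an eigenvalue, then $\sigma$ has a non-zero vector fixed by $H\cap\supp a$.
\end{lem}

\begin{proof}
For $F$ in $\Ind\sigma$, the pointwise norm $|F|$ belongs to $\Ind1$. We have
\begin{equation}\label{eq:defect}
\big\langle(\Ind1)(a)|F|,|F|\big\rangle-\big\langle(\Ind\sigma)(a)F,F\big\rangle=\int_G\oint R_F(g,\cdot)\dd a(g),
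\end{equation}
where
\begin{equation*}
R_F(g,y)=|F|(g\inv y)\,|F|(y)-\re\big\langle F(g\inv y),F(y)\big\rangle\geq0 .
\end{equation*}
This proves the inequality. If $F$ is $U$-fixed, then $R_F(g,u)=R_F(u\inv g,e)$ and $R_F(gu,e)=R_F(g,e)$ for $u\in U$. Hence, for every $h\in H$, the quantity~\eqref{eq:defect} is at least
\begin{equation}\label{eq:defect2}
c_1\,a(hU)\,R_F(h,e)=\tfrac12\,c_1\,a(hU)\,\delta(h)^{-1/2}\,\big\|\sigma(h)F(e)-F(e)\big\|^2 .
\end{equation}
Suppose that $r(\sigma)=r(1)$. Choose $U$-fixed unit vectors $F_k$ such that $\langle(\Ind\sigma)(a)F_k,F_k\rangle\to r(1)$. Then~\eqref{eq:defect} tends to zero and $|F_k|$ converges in $\CC^n$ to the Perron--Frobenius vector. In particular, $\|F_k(e)\|$ has a positive limit. By~\eqref{eq:defect2}, the vectors $\eta_k=F_k(e)/\|F_k(e)\|$ are as required. If $r(\sigma)$ is an eigenvalue, take the sequence $F_k$ to be constant.
\end{proof}

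\subsection{Trees}
Let $H$ act continuously on a tree $T$, which need not be locally finite. Passing to the convex hull of an orbit, we can assume that $T$ is countable. Let $\kappa$ be the permutation representation on $\ell^2(T)$, with its basis $(\one_x)$ indexed by the vertices. We recall the deformation of $\kappa$ from~\cite{PS,Pimsner,Valette}.

Let $|z|<1$ or $z=1$, and let $w$ be the principal square root of $1-z^2$. For adjacent vertices $x,y$, define the operator $c_z(x,y)$ by
\begin{equation*}
\one_x\mapsto w\one_x-z\one_y,\kern6mm \one_y\mapsto z\one_x+w\one_y,
\end{equation*}
all other basis vectors being fixed. Then $c_z(y,x)=c_z(x,y)\inv$. Since $T$ is a tree, taking products along paths extends $c_z$ to all pairs of vertices, with $c_z(x,y)c_z(y,t)=c_z(x,t)$. Having chosen a vertex $o$, we obtain a representation
\begin{equation*}
\sigma_z(h)=c_z(o,ho)\,\kappa(h)
\end{equation*}
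of $H$. It is continuous because it coincides with $\kappa$ on the open stabilizer of $o$. It is unitary for $z\in[0,1]$. Moreover, $\sigma_z(h)$ is a polynomial in $z$ and $w$, and only finitely many operators $c_z(o,ho)$ occur when $h$ ranges over a compact set.

Let $x_0,\ldots,x_m$ be a geodesic and put
\begin{equation*}
b_k=z^k\one_{x_0}+w\sum_{j=1}^k z^{k-j}\one_{x_j}.
\end{equation*}
By induction, $c_z(x_0,x_k)\one_{x_k}=b_k$. Therefore $c_z(x_0,x_m)$ acts by
\begin{equation}\label{eq:cocycle}
\one_{x_m}\mapsto b_m,\kern6mm \one_{x_k}\mapsto wb_k-z\one_{x_{k+1}}\kern3mm(k<m),
\end{equation}
and it fixes the other basis vectors. Since $|w|^2\leq2$, we deduce that
\begin{equation}\label{eq:entries}
\big|\langle\sigma_z(h)\one_x,\one_y\rangle\big|\leq2|z|^{d(hx,y)}
\kern4mm\text{and}\kern4mm
\|\sigma_z(h)\|\leq\frac4{1-|z|}
\end{equation}
for $|z|<1$. The second bound comes from the Schur test applied to the block of $c_z(o,ho)$ corresponding to the geodesic $[o,ho]$.

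For $z=1$, formula~\eqref{eq:cocycle} shows that $\one_o$ is fixed, so that $\sigma_1=1\oplus\sigma'$. Identify each vertex $x\neq o$ with the unoriented edge leading from $x$ towards $o$. Then~\eqref{eq:cocycle} shows further that $\sigma'$ is the permutation representation on edges, up to signs.

\begin{proof}[Proof of Theorem~\ref{ithm:bounded}]
Let $\Gamma<H$ be a free group on two generators $t_1,t_2$ that acts freely on the vertices. Being torsion-free, it acts freely on the edges, and $t_1$ is hyperbolic. Choose a compactly supported ample symmetric probability measure $a$ whose support contains $t_1$ and $t_2$. Set $\pi_z=\Ind\sigma_z$.

The restriction of $\sigma'$ to $\Gamma$ is a multiple of the regular representation, so it has no almost invariant vectors. By Lemma~\ref{lem:gap}, we have $r(\sigma')<r(1)$. Hence $r(1)$ is an exposed eigenvalue of
\begin{equation*}
\pi_1(a)=(\Ind1)(a)\oplus(\Ind\sigma')(a).
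\end{equation*}
The self-adjoint operator $\pi_z(a)$ is norm-continuous in $z\in[0,1]$. Thus, on some interval $(z_1,1]$, the number $\lambda(z)=r(\sigma_z)$ is an exposed eigenvalue. It is continuous on $(z_1,1]$ and real-analytic on $(z_1,1)$.

For $z<1$, the operators $\sigma_z(t_1^m)$ tend weakly to zero by~\eqref{eq:entries}, so that $t_1$ fixes no non-zero vector. The last part of Lemma~\ref{lem:gap} now gives $\lambda(z)<r(1)=\lambda(1)$. Therefore $\lambda'(z_0)\neq0$ for some $z_0\in(z_1,1)$. The representation $\pi_{z_0}$ is unitary, and by~\eqref{eq:entries} the norms $\|\pi_z(g)\|$ are bounded for $z$ near $z_0$, uniformly in $g\in G$. Proposition~\ref{prop:substitute} provides the desired representation.

\smallskip
We turn to the examples. A non-amenable closed group of automorphisms of a locally finite tree contains a non-abelian free group acting freely~\cite{Nebbia,PV}, so that we can take $H=G$. If $G$ is reductive of positive semisimple rank, let $H$ be a parabolic subgroup whose Levi quotient has semisimple rank one. Then $H$ is cocompact and acts on the Bruhat--Tits tree of that quotient. This action has hyperbolic elements and is doubly transitive on the infinite boundary, so ping-pong yields the free subgroup.
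\end{proof}

For $\Aut(T)$ and for reductive groups, every algebraically irreducible smooth representation is admissible; see~\cite{Olshanskii} and~\cite[VI.2.2]{Renard}. If $\smooth V$ contained a non-zero such $S$, then the finite-dimensional space $S^U$ would be dense in $V^U$. This justifies the assertion made after Theorem~\ref{ithm:bounded}.

\subsection{The top of the spectrum}
We now prepare the proof of Theorem~\ref{ithm:typeI}. Write $L_gf(y)=f(g\inv y)$ for functions $f$ on $G$. On $L^2(G)$, taken with respect to a left Haar measure, this is the regular representation $L$. Let $A=C^*_r(G)$ be the corresponding reduced $C^*$-algebra.

Since $U\backslash G/U$ is countable, there is a symmetric bi-$U$-invariant probability measure $\mu_0$ with full support. Its convolution square $\mu=\mu_0*\mu_0$ has the same properties and is a positive element of $A$. We denote its norm in $A$ by $\rho>0$.

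Consider a state $\omega$ of $A$ with $\omega(\mu)=\rho$. Let $(\pi,\HH,\xi)$ be the associated cyclic unitary representation of $G$, and put
\begin{equation*}
\fhi(g)=\langle\pi(g)\xi,\xi\rangle .
\end{equation*}
We have $\pi(\mu)\xi=\rho\xi$. Hence $\xi$ is $U$-fixed and $\fhi$ is bi-$U$-invariant.

\begin{lem}\label{lem:positive}
There are left $U$-invariant unit vectors $\xi_k\geq0$ in $L^2(G)$ such that $\langle L_g\xi_k,\xi_k\rangle\to\fhi(g)$ for all $g\in G$. The function $\fhi$ is strictly positive and satisfies
\begin{equation}\label{eq:Harnack}
\int_G\fhi(s\inv y)\dd\mu(s)=\rho\,\fhi(y),\kern6mm \fhi(s\inv y)\leq C_s\,\fhi(y)
\end{equation}
for all $s,y\in G$, where $C_s=\rho/\mu(sU)$.
\end{lem}

\begin{proof}
Every state of $A$ is a weak-$*$ limit of convex combinations of vector states of $L$; see~\cite[3.4.1]{Dixmier}. As $A$ is separable, $\omega$ is the limit of the states given by a sequence of unit vectors $\eta_k\in L^2(G,\ell^2)$. Since $\omega(p_U)=1$, we can take the $\eta_k$ to be left $U$-invariant. Their coefficients $\psi_k(g)=\langle L_g\eta_k,\eta_k\rangle$ are then bi-$U$-invariant and tend to $\fhi$ pointwise.

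Let $\xi_k$ be the pointwise norm of $\eta_k$ and let $\fhi_k(g)=\langle L_g\xi_k,\xi_k\rangle$. Then $\fhi_k\geq|\psi_k|$, and
\begin{equation*}
0\leq\int(\fhi_k-\re\psi_k)\dd\mu\leq\rho-\re\int\psi_k\dd\mu\longrightarrow0 .
\end{equation*}
Every double coset has positive measure, so that $\fhi_k\to\re\fhi$ pointwise. It follows that $|\fhi|\leq\re\fhi$, that is, $\fhi\geq0$.

The equality in~\eqref{eq:Harnack} is $\langle\pi(y)\xi,\pi(\mu)\xi\rangle=\rho\fhi(y)$. Restricting the integral to one coset $sU$ gives the inequality. Finally, taking $s=y$ gives $\fhi(y)\geq1/C_y>0$.
\end{proof}

The type~I assumption enters only in the next lemma. We use it through Glimm's theorem~\cite{Glimm}, \cite[9.1]{Dixmier}: a second countable locally compact group is of type~I if and only if, in each irreducible unitary representation, the image of the group $C^*$-algebra contains the compact operators.

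\begin{lem}\label{lem:compact}
If $G$ is of type~I, then $\omega$ can be chosen with the following property. For every open subgroup $U'\leq U$ there is a constant $C(U')$ such that
\begin{equation}\label{eq:key}
\big\|\pi(p_{U'})\pi(g)\xi\big\|\leq C(U')\,\fhi(g)\kern6mm\forall\,g\in G.
\end{equation}
\end{lem}

\begin{proof}
Consider the closed ideals $N$ of $A$ such that $\mu$ has norm $\rho$ in $A/N$. This property passes to the closure of the union of a chain. By Zorn's lemma there is a maximal such ideal $N$. Let $\omega$ come from a pure state of $A/N$ with $\omega(\mu)=\rho$. Then $\pi$ is irreducible and $\ker\pi=N$ by maximality.

By Glimm's theorem, the preimage under $\pi$ of the compact operators is an ideal strictly containing $N$. Using maximality again, we see that the essential norm $\rho_0$ of $\pi(\mu)$ satisfies $\rho_0<\rho$.

Suppose that~\eqref{eq:key} fails for some $U'$. Since $\langle\pi(p_{U'})\pi(g)\xi,\xi\rangle=\fhi(g)$, there are unit vectors $v_m$, each a positive multiple of some $\pi(p_{U'})\pi(g)\xi$, such that $\langle v_m,\xi\rangle\to0$. By~\eqref{eq:Harnack},
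\begin{equation*}
0\leq\langle v_m,\pi(s)\xi\rangle\leq C_s\langle v_m,\xi\rangle\kern6mm\forall\,s\in G.
\end{equation*}
Since $\xi$ is cyclic, $v_m$ tends weakly to zero.

The function $g\mapsto\langle\pi(g)v_m,v_m\rangle$ is non-negative because $\fhi$ is, and it equals $1$ on $U'$. Therefore, for every $j\geq1$,
\begin{equation*}
\mu^{*j}(U')\leq\limsup_m\big\langle\pi(\mu)^jv_m,v_m\big\rangle\leq\rho_0^j .
\end{equation*}
The left hand side is $\langle L(\mu)^j\eta,\eta\rangle$, where $\eta\in L^2(G)$ is the normalized characteristic function of $U'$. Thus $\eta$ belongs to the spectral subspace of $L(\mu)$ for $[0,\rho_0]$. That subspace is invariant under right translations, so it contains all left $U'$-invariant functions in $L^2(G)$. In particular it contains the range of $L(\mu)$. This forces $\rho\leq\rho_0$, a contradiction.
\end{proof}

\subsection{A positive projection}
From now on $G$ is of type~I and $\omega$ is as in Lemma~\ref{lem:compact}. Let $\BB$ be the space of real functions $f$ on $G$ that are left invariant under some open subgroup and satisfy
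\begin{equation*}
\|f\|_\fhi=\sup_{y\in G}|f(y)|/\fhi(y)<\infty .
\end{equation*}
It is a vector lattice, invariant under all $L_g$ by~\eqref{eq:Harnack}. Let $\HH_\RR$ be the closed real span of $\pi(G)\xi$. It is a real Hilbert space since $\fhi$ is real. For $v\in\HH_\RR$, define
\begin{equation*}
F_v(g)=\langle v,\pi(g)\xi\rangle .
\end{equation*}
Then $F_{\pi(s)v}=L_sF_v$ and $F_\xi=\fhi$. If $v$ is fixed by an open subgroup $U'\leq U$, then~\eqref{eq:key} shows that $F_v\in\BB$ and
\begin{equation}\label{eq:Fv}
\|F_v\|_\fhi\leq C(U')\,\|v\| .
\end{equation}
Thus $\EE=\{F_v: v\in\HH_\RR\text{ smooth}\}$ is an invariant subspace of $\BB$.

\begin{prop}\label{prop:projection}
There is a $G$-equivariant linear map $\Theta\colon\BB\to\HH_\RR$ with the following properties:
\begin{enumerate}
\item[(i)] $\|\Theta f\|\leq\|f\|_\fhi$;
\item[(ii)] $F_{\Theta f}\geq0$ whenever $f\geq0$;
\item[(iii)] $\Theta F_v=v$ for all smooth $v\in\HH_\RR$.
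\end{enumerate}
In particular, $\Pi f=F_{\Theta f}$ defines a positive projection of $\BB$ onto $\EE$.
\end{prop}

\begin{proof}
Take $\xi_k$ from Lemma~\ref{lem:positive} and set $u_k=\xi_k/\fhi$. For $f\in\BB$, the function $u_kf$ has $L^2$-norm at most $\|f\|_\fhi$. The main point is that multiplication by $u_k$ is asymptotically equivariant. To see this, consider
\begin{equation*}
Q_k(s)=\int_G\fhi(y)\fhi(s\inv y)\big(u_k(y)-u_k(s\inv y)\big)^2\dd y .
\end{equation*}
Expanding the square and changing variables in one term, we find
\begin{equation*}
Q_k(s)=\int_G\xi_k(y)^2\,\frac{\fhi(s\inv y)+\fhi(sy)}{\fhi(y)}\dd y-2\langle L_s\xi_k,\xi_k\rangle .
\end{equation*}
By~\eqref{eq:Harnack} and the symmetry of $\mu$, it follows that
\begin{equation*}
\int_GQ_k\dd\mu=2\rho-2\langle L(\mu)\xi_k,\xi_k\rangle\longrightarrow0 .
\end{equation*}
As $Q_k$ is non-negative and constant on each coset $sU$, we conclude that $Q_k(s)\to0$ for every $s$. Using~\eqref{eq:Harnack} once more,
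\begin{equation}\label{eq:asymptotic}
\big\|L_s(u_kf)-u_kL_sf\big\|_2^2\leq C_s\,\|f\|_\fhi^2\,Q_k(s)\longrightarrow0 .
\end{equation}

Let $\operatorname{Lim}$ denote the limit along a fixed free ultrafilter. For any finite family of real numbers $t_i$ and elements $s_i\in G$, the norm of $\sum_it_iL_{s_i}\xi_k$ converges to the norm of $\sum_it_i\pi(s_i)\xi$. Therefore there is a unique vector $\Theta f\in\HH_\RR$ such that
\begin{equation*}
\langle\Theta f,\pi(g)\xi\rangle=\operatorname{Lim}_k\,\langle u_kf,L_g\xi_k\rangle\kern6mm\forall\,g\in G,
\end{equation*}
and it satisfies~(i). Property~(ii) holds because $\xi_k\geq0$. Equivariance follows from~\eqref{eq:asymptotic}; in particular $\Theta f$ is smooth.

Since $u_k\fhi=\xi_k$, we have $\Theta\fhi=\xi$. By equivariance, (iii) holds on the real span of $\pi(G)\xi$. That span is preserved by $\pi(p_{U'})$, which acts on each smooth vector as a finite average. Hence every $U'$-fixed vector of $\HH_\RR$ is a limit of $U'$-fixed vectors from the span. Now~(iii) follows from~(i) and~\eqref{eq:Fv}.
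\end{proof}

\subsection{The cocompact subgroup}
The projection $\Pi$ allows us to recognize $\EE$ as a space of functions on a compact space with finitely many $U$-orbits.

\begin{proof}[Proof of Theorem~\ref{ithm:typeI}]
Suppose first that $G$ is a t.d.\ group, and keep the above notation. For the pointwise order, any $f,f'\in\EE$ have a least upper bound in $\EE$, namely $\Pi(\max(f,f'))$. Thus $\EE$ is an Archimedean vector lattice with order unit $\fhi$, and $\|\cdot\|_\fhi$ is the order unit norm.

Let $Z$ be the set of linear lattice homomorphisms $\zeta\colon\EE\to\RR$ with $\zeta(\fhi)=1$, endowed with the topology of pointwise convergence. By Kakutani's representation theorem~\cite{Kakutani}, the space $Z$ is compact and non-empty, and evaluation embeds $\EE$ isometrically as a dense subspace of $C(Z,\RR)$.

Each $L_g$ is an order automorphism of $\EE$, and $L_g\inv\fhi\geq\fhi/C_g$. Therefore $G$ acts on $Z$ by
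\begin{equation*}
g\cdot\zeta=\frac{\zeta\circ L_g\inv}{\zeta(L_g\inv\fhi)} .
\end{equation*}
This action is continuous, because $g\mapsto L_g\inv f$ is locally constant for each $f\in\EE$. For $g\in U$ the denominator is $1$.

We claim that $U$ has finitely many orbits in $Z$. Let $O_1,\ldots,O_m$ be distinct orbits; they are compact. Choose continuous functions $Z\to[0,1]$ with disjoint supports, the $i$th being equal to $1$ on $O_i$. Approximate each of them within $1/(2m)$ by an element of $\EE$ and average over $U$. We obtain $U$-fixed elements $f_i\in\EE$ such that
\begin{equation*}
\|f_i\|_\fhi\geq\tfrac12\kern4mm\text{and}\kern4mm\Big\|\sum_i\pm f_i\Big\|_\fhi\leq2\kern3mm\text{for all choices of signs.}
\end{equation*}
Let $v_i=\Theta f_i$. Then $v_i$ is $U$-fixed and $f_i=F_{v_i}$, so that $\|v_i\|\geq1/(2C(U))$ by~\eqref{eq:Fv}. On the other hand, $\|\sum_i\pm v_i\|\leq2$ by Proposition~\ref{prop:projection}(i). Averaging the square of this norm over all signs gives $\sum_i\|v_i\|^2\leq4$. Hence $m\leq16\,C(U)^2$, and the claim follows.

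Fix $\zeta\in Z$ and let $P<G$ be its stabilizer, a closed subgroup. By the claim, $U\backslash G/P$ is finite, so that $P$ is cocompact.

\smallskip
It remains to show that $P$ is amenable. The function $\beta(y)=\zeta(L_y\inv\fhi)$ is strictly positive and locally constant, and $\beta(yp)=\beta(y)\beta(p)$ for $p\in P$. By~\eqref{eq:Harnack}, every finite partial sum of $\sum_{sU\in G/U}\mu(sU)L_s\fhi$ is bounded by $\rho\fhi$. Applying the positive functional $\zeta\circ L_y\inv$, we get
\begin{equation*}
\int_G\beta(s\inv y)\dd\mu(s)\leq\rho\,\beta(y).
\end{equation*}
We now induce from $H=P$, using the ample measure $a=\mu$. For $F$ in $\Ind1$,
\begin{equation*}
2\,|F(y)F(s\inv y)|\leq|F(y)|^2\,\frac{\beta(s\inv y)}{\beta(y)}+|F(s\inv y)|^2\,\frac{\beta(y)}{\beta(s\inv y)} .
\end{equation*}
Both fractions are right $P$-invariant in $y$. We can thus apply $\oint$ and integrate over $s$. The invariance of $\oint$ and the symmetry of $\mu$ yield $r(1)\leq\rho$.

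The regular representation $\sigma$ of $P$ induces to the regular representation of $G$, so that $r(\sigma)=\rho\geq r(1)$. Since $\mu$ has full support, Lemma~\ref{lem:gap} shows that $\sigma$ has almost invariant vectors. By the Hulanicki--Reiter criterion, $P$ is amenable.

\smallskip
Finally, let $G$ be any second countable locally compact group of type~I. The quotient $G/G^\circ$ by the identity component is a t.d.\ group of type~I. By the first part, there is a closed cocompact subgroup $G_1<G$ containing $G^\circ$ such that $G_1/G^\circ$ is amenable.

Let $R$ be the amenable radical of $G_1$. By~\cite[Theorem~3.3.3]{BM}, there is an open subgroup $G_2<G_1$ of finite index, containing $R$, such that $G_2/R\cong S\times\Lambda$. Here $S$ is a connected semisimple Lie group with trivial centre and $\Lambda$ is totally disconnected. The group $\Lambda$ is a quotient of $G_2/G^\circ$ and hence is amenable. If $B$ is a minimal parabolic subgroup of $S$, then the preimage of $B\times\Lambda$ in $G_2$ is closed, amenable and cocompact in $G$.
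\end{proof}

\subsection{Conclusion}
We can now assemble the pieces.

\begin{proof}[Proof of Theorem~\ref{ithm:general}]
Suppose that $G$ is not of type~I. By Glimm's theorem, it has an irreducible unitary representation $\pi$ such that $\pi(C^*(G))$ contains no non-zero compact operator. For $U$ small enough, the projection $\pi(p_U)$ is non-zero, and so it has infinite rank. Thus $\pi$ is not admissible.

Suppose now that $G$ is of type~I, and let $P<G$ be a closed cocompact amenable subgroup as in Theorem~\ref{ithm:typeI}. If the ratio $\delta\colon P\to\RR_{>0}$ of the modular functions were trivial, then $G/P$ would carry an invariant probability measure and $G$ would be amenable. Hence Proposition~\ref{prop:character} applies with $H=P$ and $\chi=\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{icor:cg}]
By Theorem~\ref{ithm:general} and the first paragraph of its proof, we can assume that $G$ is amenable and of type~I. According to Caprace and Monod~\cite[Theorem~A]{CM}, a compactly generated non-compact t.d.\ group satisfies one of two alternatives. Either it has an infinite discrete quotient, or it has a closed cocompact normal subgroup with a non-compact topologically simple quotient and with no non-trivial discrete quotient.

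The second alternative falls under the stated exception. In the first, the discrete quotient is finitely generated and of type~I, hence virtually abelian by Thoma's theorem~\cite{Thoma}. Then an open subgroup of finite index in $G$ maps onto $\ZZ$, and Proposition~\ref{prop:character} applies.
\end{proof}

\end{document}
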